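\documentclass[11pt]{article}

\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\la}{\Lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\dn}{\partial_\nu}
\newcommand{\di}{\operatorname{div}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\wt}{\widetilde}

\numberwithin{equation}{section}

\begin{document}

\title{Interface identification: convex inclusions with the same boundary measurements.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study whether a convex inclusion of known constant conductivity is determined by one
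pair of Cauchy data. We prove that the answer is negative, even locally, in every
dimension $n\geq3$ and for every contrast. A ball shares nontrivial measurements with
smooth strictly convex bodies arbitrarily close to it. For suitable fixed voltages there
are families of such bodies, with any number of parameters, along which the measurements
do not change. The proof rests on an energy estimate of Rayleigh-Taylor type for the
linearized interface equation.
\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

Let $\Omega\subset\R^n$ be a bounded Lipschitz domain, $D\Subset\Omega$ an open set and
$k\neq1$ a positive constant. Given a voltage $\varphi\in H^{1/2}(\partial\Omega)$, let
$u\in H^1(\Omega)$ be the solution of
\begin{equation}\label{cond}
\di\big((1+(k-1)\chi_D)\nabla u\big)=0
\end{equation}
with $u=\varphi$ on $\partial\Omega$, and let
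$$
\M_D\varphi=\dn u|_{\partial\Omega}
$$
be the resulting current. Equation \eqref{cond} is also Darcy's law for the pressure of two
incompressible fluids of different viscosities separated by $\partial D$. The inverse
conductivity problem with one measurement consists in finding $D$ from $k$ and a single
pair $(\varphi,\M_D\varphi)$ with $\varphi$ not constant. We deal here with two questions
about it. Does such a pair determine $D$ when $D$ is known to be convex? Does it at least
determine $D$ among nearby domains?

Isakov \cite{I} proved uniqueness when the whole operator $\M_D$ is known. With one
measurement there is uniqueness among convex polyhedra, under a condition on their position
or on the data \cite{FI,BFS} (see \cite{Ts} for a recent stability result), and among balls
in $\R^3$ for any nontrivial data \cite{KS}. Two suitable measurements determine a polygon
\cite{Seo}. For curved boundaries there are partial results which use either the lack of
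analyticity \cite{AI} or points of high curvature \cite{LTY}. Local uniqueness was proved
in the plane by Alessandrini, Isakov and Powell \cite{AIP}, for data of index zero, and the
linearized problem was studied in \cite{FG,BFI}. We refer to \cite{A,LT} for accounts of what
remained open. The failures of uniqueness that we know of in the literature involve an unknown $k$, or an
inclusion with a cavity (a spherical shell and a suitable ball perturb a uniform field in the
same way). In the related inverse problem for the Newtonian potential, Sakai \cite{Sa} found two
Jordan domains with the same data, but convex bodies are determined, by Novikov's theorem \cite{No}.

We show that both questions have a negative answer when $n\geq3$. Write
$x=(x',z)\in\R^{n-1}\times\R$. For $m\geq1$ let $\mathcal H_m$ be the space of harmonic
polynomials in $x'$ which are homogeneous of degree $m$, and let $N_m$ be its dimension. Thus
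$N_m=2$ if $n=3$, while $N_m\to\infty$ as $m\to\infty$ if $n\geq4$. A spheroid is an
ellipsoid of revolution. A domain is called strictly convex if its boundary is $C^\infty$ with
positive principal curvatures, and voltages are called independent if they are linearly
independent modulo constants. In the three statements below $n\geq3$, $m\geq1$, $d\geq1$ and
$0<k\neq1$ are arbitrary.

\begin{thm}\label{ball}
Let $D_0\Subset\Omega$ be a ball, or any other spheroid. There are strictly convex domains
$D\neq D_0$, arbitrarily close to $D_0$ in the $C^2$ topology, for each of which the equality
$\M_D\varphi=\M_{D_0}\varphi$ holds for $N_m$ independent voltages $\varphi$.
\end{thm}

There the voltages vary with $D$. If the spheroid is flat enough they can be kept fixed.

\begin{thm}\label{family}
There exist a spheroid $D_0\Subset\Omega$, independent voltages
$\varphi_1,\dots,\varphi_{N_m}$, and a family of pairwise different strictly convex domains
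$D_t\Subset\Omega$, defined for $t$ near $0\in\R^{2d}$ and depending smoothly on $t$ in the
$C^2$ topology, such that
$$
\M_{D_t}\varphi_i=\M_{D_0}\varphi_i\qquad\text{for all $t$ and $i$.}
$$
\end{thm}

In particular, when $n\geq4$ there is no number $N$ such that any $N$ independent measurements
determine a convex inclusion locally. Within their symmetry class, voltages with this behaviour
are the rule.

\begin{thm}\label{generic}
Let $\Omega$ be the unit ball, $0\neq Y\in\mathcal H_m$, and let $S_Y$ be the closure in
$H^{1/2}(\partial\Omega)$ of the products of $Y(x')$ with polynomials in $z$. For every $\varphi$ in
an open dense subset of $S_Y$ there is a family $D_t$ as in theorem \ref{family} for which
$\M_{D_t}\varphi$ does not depend on $t$.
\end{thm}

For instance, local uniqueness fails for voltages arbitrarily close to $x_1$. We do not claim that
it fails for every voltage, and we prove nothing about convex inclusions in the plane.

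The main tool comes from the work of A. C\'ordoba, D. C\'ordoba and Gancedo on the Muskat problem
\cite{CCG}. They show that the top order term in the energy of the interface is a multiple of
$\int\sigma\,\partial^jz\cdot\la\partial^jz$, where $\widehat{\la f}(\xi)=|\xi|\hat f(\xi)$ and
$\sigma$, the Rayleigh-Taylor function, is the jump of the normal derivative of the pressure. When
$\sigma$ has the right sign they control this term with the pointwise inequality of \cite{CC},
\begin{equation}\label{pointwise}
f\la f\geq\tfrac12\la(f^2),
\end{equation}
valid for smooth real periodic $f$. Our problem has no time variable, but the same structure
appears in it.

The paper is arranged in the following way. In section 2 we reduce the problem, for bodies of
revolution, to an equation for the meridian curve. If $a$ and $\sigma$ describe the potential and its
normal derivative along the meridian, the linearization is, up to a weight,
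$$
L\rho=k\,\sigma\la\rho-a'\rho'+\text{lower order terms},
$$
and
$$
\operatorname{ind}L=1-\frac1\pi\Big[\arg(a'+ik\sigma)\Big]_{\text{north pole}}^{\text{south pole}}
\qquad\text{(section 3)}.
$$
We start from fields for which $\sigma$ vanishes near some critical points of $a$, so that $L$ is not
elliptic. Then we restore ellipticity by giving $\sigma$, near those points, a small size $\ep$ and
the sign of $a''$. This plays the part of the Rayleigh-Taylor condition, and the argument of
\cite{CCG} gives for the transposed operator
$$
\|g\|_{H^j}\leq C\big(\|L^tg\|_{H^j}+\|g\|_{L^2}\big)\qquad\text{(section 4)},
$$
uniformly in $\ep$. With this estimate we produce a kernel of $L$ on any spheroid (section 5), and
a surjective $L$ of index $2d$ on a flat one (section 6). Section 7 shows that the interfaces are
smooth, and the three theorems are proved in section 8. A computation on thin domains is left to the
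appendix.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The interface equation}

Let $r=|x'|$. After a similarity, $D_0$ is obtained by rotating around the $z$ axis an ellipse of
length $2\pi$. We parameterize it by arc length, $\gamma(s)=(r(s),z(s))$, $s\in\T=\R/2\pi\Z$, with
$r$ odd and positive on $(0,\pi)$, $z$ even, and outer normal $\nu=(\nu_r,\nu_z)=(-z',r')$. The points
$s=0,\pi$ are the poles. Notice that $\nu_r/r$ is smooth, even and positive.

A function $\wt U(r,z)$ which is even in $r$ can be regarded as a rotation invariant function on
$\R^n$, and also on $\R^{n+2m}$. We write $\wt D\subset\R^{n+2m}$ for the body with the same meridian
as $D$. For $Y\in\mathcal H_m$ we have the classical identities
\begin{equation}\label{shift}
\begin{split}
\Delta(Y\wt U)&=Y\Big(\wt U_{rr}+\frac{n+2m-2}{r}\wt U_r+\wt U_{zz}\Big),\\
\dn(Y\wt U)&=Y\Big(\dn\wt U+m\frac{\nu_r}{r}\wt U\Big).
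\end{split}
\end{equation}
Hence $Y\wt U$ is harmonic in $D$ when $\wt U$ is harmonic in $\wt D$.

A \emph{profile} is a function $a=r^m\wt a$ with $\wt a\in C^\infty(\T)$ real and even. The space of
profiles, with the $C^\infty$ topology of $\wt a$, is denoted by $\V$. Given $a\in\V$, let $\wt U$ be
the harmonic extension of $\wt a$ to $\wt D_0$, and put
$$
\wt\N\wt a=\dn\wt U+m\frac{\nu_r}{r}\wt a,\qquad \sigma=\N a=r^m\wt\N\wt a .
$$
The Cauchy data of $U=Y\wt U$ on $\partial D_0$ are $aY(x'/r)$ and $\sigma Y(x'/r)$. If $U$ is the
interior part of a solution of \eqref{cond}, the normal derivative of that solution jumps by
$(k-1)\sigma Y(x'/r)$. So $\sigma$ is our Rayleigh-Taylor function. We shall also use
$$
w=r^{n-2},\qquad q=\frac{m(m+n-3)}{r^2}\geq\frac1{r^2}.
$$
In the half ellipse $r>0$ the function $V=r^m\wt U$ satisfies
\begin{equation}\label{meridian}
\D V:=V_{rr}+\frac{n-2}{r}V_r+V_{zz}-qV=0,
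\end{equation}
with $V=0$ on the axis, and $V=a$, $\dn V=\N a$ on the meridian.

We say that $a$ is \emph{extendable} if there is an invariant function $\wt u$, harmonic in a full
neighborhood of $\partial\wt D_0$, with
\begin{equation}\label{ext}
\wt u=\wt a,\qquad \dn\wt u+m\frac{\nu_r}{r}\wt u=k\,\wt\N\wt a\qquad\text{on }\partial\wt D_0 .
\end{equation}
We say that $a$ is \emph{polynomial} if $\wt U$ is a polynomial.

\begin{lemma}\label{poly}
Polynomial profiles are extendable, and they are dense in $\V$. If $a$ is polynomial and
$Y\in\mathcal H_m$, there is a solution $u_Y$ of \eqref{cond} in all of $\R^n$, for $D=D_0$, which
equals $Y\wt U$ in $D_0$ and depends linearly on $Y$. It is the sum of a harmonic polynomial and a
function in $\dot H^1(\R^n)$.
\end{lemma}

Proof: The first assertion follows from the Cauchy-Kovalevskaya theorem. For the density we dilate
$\wt U$ slightly, approximate it by harmonic polynomials using Runge's theorem, and average over the
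rotations.

Let $U=Y\wt U$ and let $v\in\dot H^1(\R^n)$ solve $\Delta v=-(k-1)\di(\chi_{D_0}\nabla U)$. It is a
single layer potential whose normal derivative jumps by $(k-1)\dn U$. By the theorem of Ferrers and
Dyson, the Newtonian potential of a polynomial density on an ellipsoid is a polynomial inside the
ellipsoid (see \cite{KL}). So $v$ agrees in $D_0$ with a harmonic polynomial $v_0$, and we take
$u_Y=U-v_0+v$. q.e.d.

\medskip

Let $X_e$ be the space of even functions in $C^{2,1/2}(\T)$, and $X_o$ the space of odd functions in
$C^{1,1/2}(\T)$. For small $\rho\in X_e$ let $D_\rho$ be the body with meridian
$$
\Gamma=(\Gamma_1,\Gamma_2)=\gamma+\rho\nu .
$$
Its principal curvatures are positive, and different $\rho$ give different bodies. Given an extendable
$a$, let $\wt U_\rho$ be the harmonic function in $\wt D_\rho$ which equals $\wt u$ on the boundary. We
define
\begin{equation}\label{F}
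G=(k\,\dn\wt U_\rho-\dn\wt u)\circ\Gamma,\qquad
\F(a,\rho)=\Gamma_1G-(k-1)m\frac{\Gamma_2'}{|\Gamma'|}\,\wt u\circ\Gamma ,
\end{equation}
where the normal derivatives are taken on $\partial\wt D_\rho$. By \eqref{shift}, on $\partial D_\rho$ we have
\begin{equation}\label{flux}
k\,\dn(Y\wt U_\rho)-\dn(Y\wt u)=Y\,\F(a,\rho)/\Gamma_1 .
\end{equation}
In particular $\F(a,0)=0$.

\begin{lemma}\label{same}
Let $a$ be extendable, and let $u\in H^1(\Omega)$ be a solution of \eqref{cond} for $D_0$ which equals
$Y\wt U$ in $D_0$. Let $\varphi$ be its trace on $\partial\Omega$. If $\rho$ is small and
$\F(a,\rho)=0$, then $\M_{D_\rho}\varphi=\M_{D_0}\varphi$.
\end{lemma}

Proof: By \eqref{ext} and uniqueness for the Cauchy problem, $u=Y\wt u$ just outside $D_0$. Hence the
exterior part of $u$ continues harmonically to $\Omega\setminus D_\rho$. Complete it with
$Y\wt U_\rho$ inside $D_\rho$. The new function is continuous across $\partial D_\rho$, and by
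\eqref{flux} it solves \eqref{cond} for $D_\rho$. Near $\partial\Omega$ it coincides with $u$. q.e.d.

\medskip

The formulas \eqref{F} make sense for any parameterized curve $\Gamma$ which is $C^1$ close to $\gamma$,
with $\Gamma_1$ odd and $\Gamma_2$ even. For every $j\geq2$,
\begin{equation}\label{smoothG}
\Gamma\in C^{j,1/2}\longmapsto G\in C^{j-1,1/2}\quad\text{is a $C^\infty$ map.}
\end{equation}
Indeed, rotating $\Gamma-\gamma$ we get a $C^{j,1/2}$ vector field on $\partial\wt D_0$. We extend it
constantly along the normals, cut it off and add the identity. This gives a diffeomorphism of
$\wt D_0$ onto the new body which is an affine function of $\Gamma$. The Dirichlet problem pulled back
to $\wt D_0$ depends smoothly on $\Gamma$, and it is invertible in H\"older spaces by Schauder theory.
This proves \eqref{smoothG}.

It follows that, when $a$ ranges over a finite dimensional space of extendable profiles and $\rho$ over a
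neighborhood of $0$ in $X_e$, the map $\F$ is smooth with values in $X_o$. It is linear in $a$. Its
derivative is given by the usual shape derivative (see \cite{BFI,HR}).

\begin{lemma}\label{lin}
We have $\partial_\rho\F(a,0)=(k-1)L_a$, where
\begin{equation}\label{L}
L_a\rho=r^{1-m}\Big(k\,\N(\sigma\rho)-\frac1w(wa'\rho)'+qa\rho\Big),\qquad\sigma=\N a .
\end{equation}
\end{lemma}

Proof: Let $U=Y\wt U$ and $u=Y\wt u$. Differentiating the Dirichlet condition, we find that the variation
of $Y\wt U_\rho$ is the harmonic function with boundary values $\rho(\dn u-\dn U)=(k-1)\rho\,\dn U$. Its
contribution to the left side of \eqref{flux} has profile $k(k-1)\N(\sigma\rho)$.

The harmonic function $\Psi=kU-u$ satisfies $\Psi=(k-1)U$ and $\dn\Psi=0$ on $\partial D_0$. Therefore the
motion of the point and of the normal contributes
$$
\rho\,\dn^2\Psi-\nabla_T\rho\cdot\nabla_T\Psi=-\di_T(\rho\nabla_T\Psi)=-(k-1)\di_T(\rho\nabla_TU),
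$$
where the subscript $T$ denotes tangential operators. Since $Y$ is an eigenfunction on the sphere $S^{n-2}$ with eigenvalue
$m(m+n-3)$, the profile of $\di_T(\rho\nabla_TU)$ is $w^{-1}(wa'\rho)'-qa\rho$. Finally, the right side of
\eqref{flux} has profile $\Gamma_1^{m-1}\F$, and $\F(a,0)=0$. q.e.d.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The linearized operator}

Formula \eqref{L} defines $L_a$ for every $a\in\V$. It can be written as
\begin{equation}\label{L2}
L_a\rho=k\,r\,\wt\N(B\rho/r)-A\rho'+Z\rho ,
\end{equation}
where
\begin{align*}
A&=r^{1-m}a'=mr'\wt a+r\wt a',\qquad B=r^{1-m}\sigma=r\,\wt\N\wt a,\\
Z&=\Big(m(m+n-3)\frac{z'^2}{r}-mr''\Big)\wt a-(n+2m-2)r'\wt a'-r\wt a'' .
\end{align*}
These functions are smooth on $\T$; $A$ is even, and $B$, $Z$ are odd. At a pole $A=\pm m\wt a$. By
Schauder theory
\begin{equation}\label{cont}
\|L_a\|_{X_e\to X_o}\leq C\|\wt a\|_{C^4}.
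\end{equation}
For $f$, $g$ of the same parity we put $\langle f,g\rangle=\frac12\int_\T fg\,ds$, and $L_a^t$ denotes the
transpose of $L_a$ for this pairing. A function or distribution with compact support in $(0,\pi)$ is identified with its
extension to $\T$ of the required parity.

\begin{lemma}\label{N}
The operator $\N$ is an isomorphism of $\V$, symmetric with respect to $w\,ds$ on $(0,\pi)$. Moreover:
\begin{itemize}
\item[i)] If $\N a\geq0$ on $(0,\pi)$ and $a\neq0$, then $\wt a>0$ on $\T$.
\item[ii)] If $a$ attains a positive maximum over $[0,\pi]$ at $s_0$, then $\N a(s_0)\geq0$.
\item[iii)] If $a=\N a=0$ on an interval, then $a=0$.
\item[iv)] Let $I$ and $O$ be disjoint intervals in $(0,\pi)$, with $I$ compact and $O$ open. The
restrictions to $I$ of the profiles with $\N a\in C_c^\infty(O)$ are dense in $C^2(I)$.
\end{itemize}
\end{lemma}

Proof: $\wt\N$ is the Dirichlet-to-Neumann operator of $\wt D_0$ plus a smooth positive function. It is
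thus elliptic of order one, positive and self-adjoint, so it is invertible on smooth functions and on
distributions. The surface measure is a multiple of $r^{2m}w\,ds$, which gives the symmetry.

If $\wt a$ had a non-positive minimum, Hopf's lemma would give $\wt\N\wt a<0$ there, unless $\wt a=0$. This
proves i). Since $q>0$, the solution $V$ of \eqref{meridian} has no positive interior maximum, which gives
ii). Part iii) is uniqueness for the Cauchy problem.

For iv), take a distribution $T$ supported in $I$ which annihilates those restrictions. By symmetry
$\N^{-1}T=0$ on $O$. The corresponding harmonic function in $\wt D_0$ is smooth up to the boundary over
$O$ and has zero Cauchy data there. So it vanishes, and $T=0$. q.e.d.

\medskip

Let $\V_0$ be the space of profiles with $\N a\in C_c^\infty(0,\pi)$. Fix a compact set $K\subset(0,\pi)$ and
consider the operator $\phi\mapsto r\wt\N(\phi/r)$ on odd functions supported in $K\cup(-K)$. Near $K$, the
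equation for $\wt U$ in the $(r,z)$ plane has smooth coefficients and its principal part is the Laplacian.
Therefore the operator is there a classical pseudodifferential operator with principal symbol $|\xi|$ (see
\cite{Ta}, chapter 7). Away from $K\cup(-K)$, and in particular at the poles, it is smoothing. So it has the
form $\la+R$, with $R$ a pseudodifferential operator of order zero on $\T$ which preserves parity. If $\N a$ is
supported in $K$ we obtain
\begin{equation}\label{Lt}
\begin{split}
L_a\rho&=k(\la+R)(B\rho)-A\rho'+Z\rho,\\
L_a^tg&=kB(\la+R^t)g+(Ag)'+Zg .
\end{split}
\end{equation}
We say that $a\in\V_0$ is \emph{elliptic} if $A+ikB$ does not vanish on $\T$. Since $B=0$ at the poles, this
implies that $\wt a\neq0$ there, and that the increment of $\arg(A+ikB)$ over $[0,\pi]$ equals $\ell\pi$ for
some integer $\ell$.

\begin{lemma}\label{index}
If $a\in\V_0$ is elliptic, then $L_a:X_e\to X_o$ is Fredholm of index $1-\ell$. The distributions annihilated by
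$L_a$ or by $L_a^t$ are smooth, and the range of $L_a$ is the annihilator of the odd solutions of $L_a^tg=0$.
\end{lemma}

Proof: By \eqref{Lt}, $L_a$ is a pseudodifferential operator on $\T$ which reverses parity, with principal symbol
$kB|\xi|-iA\xi\neq0$. Everything but the value of the index is standard elliptic theory (for H\"older spaces
see \cite{Ta}, chapter 13). The index depends only on the principal part $kB\la-A\partial_s$. Write
$A+ikB=\pm\exp(i\ell s+\phi(s))$, with $\phi$ periodic and $\phi(-s)=\overline{\phi(s)}$. Replacing $\phi$ by
$t\phi$, $0\leq t\leq1$, we are reduced to the operator
$$
\sin(\ell s)\la-\cos(\ell s)\partial_s:\quad\cos(ls)\longmapsto l\sin((l+\ell)s),\qquad l\geq0 .
$$
It maps the even functions with frequencies $l>|\ell|$ isomorphically onto the odd functions with frequencies
greater than $|\ell|+\ell$. These subspaces have codimensions $|\ell|+1$ and $|\ell|+\ell$. q.e.d.

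\begin{lemma}\label{dual}
Let $a\in\V_0$ with $\wt a\neq0$ at the poles, and let $g$ be a smooth odd solution of $L_a^tg=0$. Then
$v=r^{1-m}g/w$ belongs to $C_c^\infty(0,\pi)$ and
\begin{equation}\label{eqv}
k\,\sigma\,\N v+a'v'+qav=0 .
\end{equation}
Furthermore, for every $\beta\in\V$,
\begin{equation}\label{pair}
\langle L_\beta\rho,g\rangle=\int_0^\pi\rho\,\big(k\,\N\beta\,\N v+\beta'v'+q\beta v\big)\,w\,ds .
\end{equation}
\end{lemma}

Proof: Near a pole we have $B=0$ and $A\neq0$, so $g$ solves the regular differential equation $(Ag)'+Zg=0$.
Being odd, $g$ vanishes at the pole, and hence near it. Now \eqref{pair} follows from \eqref{L} and the symmetry of
$\N$. Taking $\beta=a$ we get \eqref{eqv}. q.e.d.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Estimates on $L_a^t$}

We call $a_0\in\V_0$ a \emph{model profile} if $\wt a_0\neq0$ at the poles, the functions $a_0'$ and
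$\sigma_0=\N a_0$ have only finitely many common zeros $s_1,\dots,s_p$ in $(0,\pi)$, and
$$
a_0''(s_i)\neq0,\qquad\sigma_0\equiv0\ \text{ near }s_i .
$$
The $s_i$ are its \emph{stagnation points}. Fix $e\in\V_0$ satisfying the sign condition
\begin{equation}\label{RT}
\N e=\sign a_0''(s_i)\qquad\text{near each }s_i .
\end{equation}
Fix also a finite dimensional space $E\subset\V_0$ such that $\N\beta$ vanishes near every $s_i$ when $\beta\in E$.
We consider the profiles
\begin{equation}\label{pert}
a=a_0+\ep e+\beta,\qquad\ep\geq0,\quad\beta\in E .
\end{equation}
They are elliptic when $\ep>0$ and $\ep+|\beta|$ is small. Indeed, $B\neq0$ in a fixed neighborhood of each $s_i$, and
elsewhere $A+ikB\neq0$ by continuity.

\begin{prop}\label{energy}
There is $j_0$ such that, for each integer $j\geq j_0$, we have
\begin{equation}\label{est}
\|g\|_{H^j}\leq C\big(\|L_a^tg\|_{H^j}+\|g\|_{L^2}\big)
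\end{equation}
for all smooth odd $g$ and all profiles \eqref{pert} with $\ep+|\beta|$ small enough. The constant $C$ does not depend
on $\ep$ or $\beta$. The odd solutions $g\in H^{j_0}$ of $L_{a_0}^tg=0$ are smooth and form a finite dimensional space.
\end{prop}

Proof: Let $\pm$ be the sign of $a_0''(s_i)$. Choose a cut-off $\chi_i$, equal to $1$ near $s_i$, whose support is so small that on it
$$
\pm A'\geq c_0>0,\qquad B=\pm\ep\,r^{1-m},
$$
for all small $\ep$ and $\beta$. Let $\psi$ be an even cut-off which vanishes near the points $s_i$, $-s_i$, and equals $1$
outside the sets $\{\chi_i=1\}$ and their reflections.

On the support of $\psi$ the operator $L_{a_0}^t$ is elliptic. The difference $L_a^t-L_{a_0}^t$ has small norm from $H^j$ to
$H^{j-1}$, and the commutator $[L_a^t,\psi]$ has order zero. Hence
\begin{equation}\label{away}
\|\psi g\|_{H^j}\leq C\big(\|L_a^tg\|_{H^{j-1}}+\|g\|_{H^{j-1}}\big).
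\end{equation}

Next let $f=\chi_ig$, and let $\omega\geq0$ be a smooth function on $\T$ equal to $r^{1-m}$ on the support of $\chi_i$. From
\eqref{Lt} we get
$$
\pm k\ep\,\omega\la f+(Af)'+Zf=\chi_iL_a^tg+A\chi_i'g\mp k\ep\,\omega\big([\chi_i,\la]+\chi_iR^t\big)g .
$$
We differentiate $j$ times, multiply by $\pm f_j$, where $f_j=\partial_s^jf$, and integrate. Using
$\int Af_j'f_j=-\frac12\int A'f_j^2$ and $\chi_i'g=\chi_i'\psi g$, we obtain
\begin{align*}
I_1+I_2&:=k\ep\int_\T\omega f_j\la f_j\,ds\pm\int_\T\Big(\big(j+\tfrac12\big)A'+Z\Big)f_j^2\,ds\\
&\leq C\|f_j\|_{L^2}\big(\|L_a^tg\|_{H^j}+\|\psi g\|_{H^j}+\ep\|g\|_{H^j}+\|g\|_{H^{j-1}}\big).
\end{align*}
The term $I_1$ has half a derivative too many. But thanks to \eqref{RT} its weight is non-negative, and we can argue as in
\cite{CCG}, section 10. By \eqref{pointwise},
$$
I_1\geq\frac{k\ep}{2}\int_\T\omega\,\la(f_j^2)\,ds=\frac{k\ep}{2}\int_\T(\la\omega)f_j^2\,ds\geq-C\ep\|f_j\|^2_{L^2}.
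$$
If $j_0$ is so large that $j_0c_0\geq\|Z\|_{L^\infty}+1$, then $I_2\geq\|f_j\|_{L^2}^2$. We sum over $i$, add \eqref{away} and
use that $g$ is odd, to find
$$
\|g\|_{H^j}\leq C\big(\|L_a^tg\|_{H^j}+\ep\|g\|_{H^j}+\|g\|_{H^{j-1}}\big).
$$
For small $\ep$, interpolation gives \eqref{est}.

Finally let $L_{a_0}^tg=0$ with $g\in H^{j_0}$. Away from the stagnation points and their reflections, $g$ is smooth by
ellipticity. Near $s_i$ it solves $(Ag)'+Zg=0$, and $A$ has a simple zero there. So on each side of $s_i$ it is a constant multiple of
$|s-s_i|^{\theta_i}\phi_i(s)$, with $\theta_i\in\R$ and $\phi_i$ smooth and positive. We take $j_0>\theta_i+2$ for all $i$.
Then such a function lies in $H^{j_0}$ only if it is smooth. By \eqref{est} and Rellich's theorem the space of solutions has finite
dimension. q.e.d.

\medskip

The gain coming from $I_2$ at high regularity is a one dimensional case of the radial point estimates of Melrose \cite{Me}. For
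estimates of that kind which are uniform in a small viscosity, see \cite{DZ}. From now on we assume that $j_0\geq3$.

\begin{lemma}\label{compact}
Let $\Pi$ be a bounded linear map from the odd functions in $H^3$ to a finite dimensional space, and suppose that it is injective on
the smooth odd solutions of $L_{a_0}^tg=0$. Then for each $j\geq j_0$, all small $\ep+|\beta|$ and all smooth odd $g$,
$$
\|g\|_{H^j}\leq C\big(\|L_a^tg\|_{H^j}+|\Pi g|\big).
$$
\end{lemma}

Proof: Otherwise there are profiles $a_l\to a_0$ of the form \eqref{pert} and functions $g_l$ with $\|g_l\|_{H^j}=1$,
$L_{a_l}^tg_l\to0$ in $H^j$ and $\Pi g_l\to0$. By \eqref{est} the norms $\|g_l\|_{L^2}$ are bounded below. So a subsequence converges
weakly in $H^j$ to some $g\neq0$ with $L_{a_0}^tg=0$ and $\Pi g=0$. By proposition \ref{energy}, $g$ is smooth, which contradicts the
hypothesis. q.e.d.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
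\section{A kernel for $L_a$}

In this section $D_0$ is any spheroid. We prove the following result.

\begin{prop}\label{kernel}
There exist an elliptic profile $a_*\in\V_0$, a smooth even function $\rho_*\neq0$ and a finite dimensional space $E\subset\V$ such that
$L_{a_*}\rho_*=0$ and the map
\begin{equation}\label{joint}
X_e\times E\to X_o,\qquad(\rho,\beta)\longmapsto L_{a_*}\rho+L_\beta\rho_* ,
\end{equation}
is onto.
\end{prop}

The proof has three steps.

\subsection{The model profile}

Take intervals $I$ and $O$ as in lemma \ref{N} iv). By that lemma there is a profile $a$, with $\N a\in C_c^\infty(O)$, which has the
following property:
\begin{quote}
(P) $a>0$ on $I$. It has exactly two critical points $s_1<s_2$ in $I$, both interior, and they satisfy $a''(s_1)>0$ and
$a''(s_2)<-q(s_2)a(s_2)$.
\end{quote}
Indeed, (P) defines a nonempty open subset of $C^2(I)$. Adding a small multiple of $\N^{-1}\omega$, where
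$0\leq\omega\in C_c^\infty(O)$ and $\omega\neq0$, we can assume by lemma \ref{N} i) that $\wt a\neq0$ at the poles.

It remains to remove the other common zeros of $a'$ and $\N a$. Choose two closed arcs around the poles, disjoint from $I$, on which
$A\neq0$. Let $K$ be the closure of the part of $(0,\pi)$ lying outside these arcs and outside $I$. Let $I'$ be a compact neighborhood of
$[s_1,s_2]$ contained in the interior of $I$, and consider the profiles $\beta$ with $\N\beta\in C_c^\infty((0,\pi)\setminus I')$. For
every $s\in K$ the map
$$
\beta\longmapsto(\beta'(s),\N\beta(s))
$$
is onto $\R^2$. In fact $\N\beta(s)$ can be prescribed, and lemma \ref{N} iv) gives a $\beta$ with $\N\beta(s)=0\neq\beta'(s)$. By compactness,
a finite dimensional space of such $\beta$ serves for all $s$ in a neighborhood of $K$. The pairs $(s,\beta)$ with
$(a+\beta)'(s)=\N(a+\beta)(s)=0$ then form a submanifold of codimension two, so its projection on the $\beta$ variable has measure zero. We
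pick a small $\beta$ outside this projection.

Then $a_0=a+\beta$ is a model profile which satisfies (P). Its stagnation points are the two points in (P), which we call again $s_1$ and $s_2$,
and $\sigma_0=0$ in a neighborhood of $[s_1,s_2]$.

\subsection{A singular solution}

Let $\lambda_i=q(s_i)a_0(s_i)/|a_0''(s_i)|$, so that $\lambda_1>0$ and $0<\lambda_2<1$. Near $[s_1,s_2]$ we have
$$
\frac{qa_0}{a_0'}=\frac{\lambda_1}{s-s_1}+\frac{\lambda_2}{s_2-s}+\text{a smooth function}.
$$
Hence the equation $(wa_0'\rho)'=wqa_0\rho$ has a solution of the form
$$
\rho_0=\phi(s)\,(s-s_1)_+^{\lambda_1-1}\,(s_2-s)_+^{-\lambda_2-1},
$$
with $\phi$ smooth and positive. The last factor is the distributional derivative of the integrable function
$\lambda_2^{-1}(s_2-s)_+^{-\lambda_2}$. The equation holds also across $s_1$ and $s_2$, because the identities
$x\,x_+^{\lambda-1}=x_+^\lambda$ and $(x_+^\lambda)'=\lambda x_+^{\lambda-1}$ are valid in the sense of distributions for $\lambda=\lambda_1$ and
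$\lambda=-\lambda_2$. Since $\sigma_0\rho_0=0$, we conclude that
$$
\rho_0\in H^{-2},\qquad L_{a_0}\rho_0=0 .
$$

Now let $g\neq0$ be a smooth odd solution of $L_{a_0}^tg=0$, and let $v$ be as in lemma \ref{dual}. On $(s_1,s_2)$ equation \eqref{eqv} reads
$a_0'v'+qa_0v=0$. Its nonzero solutions grow like $(s-s_1)^{-\lambda_1}$ near $s_1$. So $v$ vanishes on $[s_1,s_2]$ together with all its derivatives, and
\eqref{pair} gives
$$
\langle L_\beta\rho_0,g\rangle=k\int_{s_1}^{s_2}\rho_0\,\N\beta\,\N v\,w\,ds\qquad\text{whenever }\N\beta\in C_c^\infty(s_1,s_2).
$$
By lemma \ref{N} iii), $\N v$ does not vanish identically on $(s_1,s_2)$, while $\rho_0>0$ there. So this integral is different from zero for some $\beta$.

The functions $g$ form a finite dimensional space, by proposition \ref{energy}. Therefore there is a finite dimensional space $E$ of profiles with
$\N\beta\in C_c^\infty(s_1,s_2)$ such that the map $\Pi:H^3\to E^*$,
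$$
(\Pi g)(\beta)=\langle L_\beta\rho_0,g\rangle,
$$
satisfies the hypothesis of lemma \ref{compact}.

\subsection{Removing the singularity}

Take $e$ as in \eqref{RT} and fix $j\geq j_0$. For $a=a_0+\ep e+\beta$, with $\ep+|\beta|$ small, lemma \ref{compact} gives
\begin{equation}\label{two}
\|g\|_{H^l}\leq C\big(\|L_a^tg\|_{H^l}+|\Pi g|\big),\qquad l=j,\ j+1 .
\end{equation}
Since $L_e\rho_0\in H^{-j}$, the case $l=j$ and the Hahn-Banach theorem provide an even $\rho_1\in H^{-j}$ and some $\beta_1\in E$ with
\begin{equation}\label{HB}
L_a\rho_1+L_{\beta_1}\rho_0=-\ep L_e\rho_0,\qquad\|\rho_1\|_{H^{-j}}+|\beta_1|\leq C_1\ep .
\end{equation}
Here $C_1$ does not depend on $\ep$ or $\beta$.

Fix a small $\ep>0$. To each $\beta$ in the ball $|\beta|\leq C_1\ep$ of $E$ we assign the set of those $\beta_1$ for which \eqref{HB} holds with some $\rho_1$.
It is a nonempty convex subset of the same ball. The graph of this correspondence is closed, because bounded sets of $H^{-j}$ are weakly precompact. By
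Kakutani's fixed point theorem there is a solution of \eqref{HB} with $\beta_1=\beta$. For this solution put $a_*=a$ and $\rho_*=\rho_0+\rho_1$. As $L_a$ is
linear in $a$,
$$
L_{a_*}\rho_*=L_{a_0}\rho_0+\ep L_e\rho_0+L_\beta\rho_0+L_{a_*}\rho_1=0 .
$$
For small $\ep$ we have $\rho_*\neq0$. The profile $a_*$ is elliptic, so $\rho_*$ is smooth.

Suppose that \eqref{joint} is not onto. By lemma \ref{index} there is a smooth odd $g\neq0$ with $L_{a_*}^tg=0$ and $\langle L_\beta\rho_*,g\rangle=0$ for all
$\beta\in E$. Then $(\Pi g)(\beta)=-\langle L_\beta\rho_1,g\rangle$, so that $|\Pi g|\leq C\ep\|g\|_{H^{j+1}}$. For small $\ep$ this contradicts \eqref{two} with
$l=j+1$. Proposition \ref{kernel} is proved. q.e.d.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The index on flat spheroids}

Here we begin with a field for which $\sigma\geq0$, and we make $\sigma$ slightly negative near $d$ local maxima of $a$. The operator stays surjective, and each
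of these points raises its index by two.

\begin{prop}\label{onto}
For every $d\geq1$ there are a spheroid $D_0$ and an elliptic profile $a_*\in\V_0$ such that $L_{a_*}:X_e\to X_o$ is onto and its kernel has dimension $2d$.
\end{prop}

Proof: Lemma \ref{thin} in the appendix gives a spheroid, a compact interval $I\subset(0,\pi)$ and a profile $a\neq0$ with $\N a\geq0$ on $(0,\pi)$ and $\N a=0$ on $I$.
In addition, $I$ contains $d$ disjoint compact intervals, on each of which the maximum of $a$ exceeds its values at the endpoints. This last property survives uniformly
small changes of $a$ on $I$. We make three such changes, keeping $\N a\geq0$.

First we cut $\N a$ off in very small neighborhoods of the poles. This changes $\wt\N\wt a$ little in $L^2(\partial\wt D_0)$, hence $a$ little in $H^1(I)$. Now
$a\in\V_0$, and $\wt a>0$ by lemma \ref{N} i).

Next we take an open interval $O$ where $\N a>0$ and, by lemma \ref{N} iv), a profile $\beta$ with $\N\beta\in C_c^\infty(O)$ and $\beta'\neq0$ on $I$. We replace $a$ by
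$a-\tau\beta$, where $\tau$ is a small regular value of $a'/\beta'$ on $I$. Then $a$ has $d$ nondegenerate local maxima in the interior of $I$. We surround them with disjoint
compact intervals $J_1,\dots,J_d\subset I$ on which $a''<0$. We also choose two closed arcs around the poles on which $A\neq0$ and $\N a=0$.

Finally we add a small positive multiple of $\N^{-1}\omega$, where $\omega\geq0$ is smooth and vanishes exactly on these two arcs and on the $J_i$. The result is a model profile
$a_0$ with
$$
\sigma_0\geq0,\qquad\wt a_0>0 .
$$
It has exactly $d$ stagnation points, one inside each $J_i$, and they are local maxima.

Let $g$ be a smooth odd solution of $L_{a_0}^tg=0$ and let $v$ be as in lemma \ref{dual}. If $v$ had a positive maximum, at that point lemma \ref{N} ii) would give
$$
k\sigma_0\N v+a_0'v'+qa_0v\geq qa_0v>0,
$$
against \eqref{eqv}. The same applies to $-v$, so $g=0$.

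Choose $e$ as in \eqref{RT}, with $\N e\leq0$ supported in the interiors of the $J_i$, and let $a_*=a_0+\ep e$ with $\ep>0$ small. By lemma \ref{compact} with $\Pi=0$, the
operator $L_{a_*}^t$ is injective on smooth odd functions. By lemma \ref{index}, $L_{a_*}$ is onto.

To find the index we follow the curve $A+ikB$ as $s$ goes from $0$ to $\pi$. It starts on the positive real axis and ends on the negative one. Along each $J_i$ it goes from the
positive to the negative axis within the closed lower half plane, and its argument changes by $-\pi$. Outside the $J_i$ it lies in the closed upper half plane. So the argument changes
by $-\pi$ between two consecutive intervals, and by $0$ before the first and after the last. Therefore $\ell=1-2d$, and the index is $2d$. q.e.d.

\begin{rem}
Both propositions \ref{kernel} and \ref{onto} use that $q>0$. For $n=2$ the only nonconstant mode is $m=1$, and then $q=0$. This is why the construction does not apply in the plane.
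\end{rem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The regularity of the interface}

\begin{lemma}\label{reg}
Let $a_*$ belong to a finite dimensional space $E_1$ of extendable profiles. Suppose that $L_{a_*}:X_e\to X_o$ is Fredholm and that $\wt a_*\neq0$ at the poles. If
$(a,\rho)\in E_1\times X_e$ is close enough to $(a_*,0)$ and $\F(a,\rho)=0$, then $\rho\in C^\infty(\T)$. In particular $D_\rho$ is strictly convex.
\end{lemma}

Proof: We use the parameter argument of Angenent \cite{An}. Let $\psi_\tau$ be the flow of $\sin s\,\partial_s$, which consists of odd diffeomorphisms of $\T$. Let $\mathcal C^j$ be the
set of functions $f$ such that $\tau\mapsto f\circ\psi_\tau$ is smooth near $\tau=0$ with values in $C^{j,1/2}$. This set is an algebra which contains $C^\infty(\T)$. It is preserved by
$\sin s\,\partial_s$, as one sees differentiating in $\tau$. Hence its elements are smooth away from the poles.

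The formulas \eqref{F} commute with changes of parameter. So $\rho_\tau=\rho\circ\psi_\tau$ solves $\F_\tau(a,\rho_\tau)=0$, where $\F_\tau$ is defined like $\F$ with
$\gamma\circ\psi_\tau$ and $\nu\circ\psi_\tau$ in place of $\gamma$ and $\nu$. By \eqref{smoothG}, $\F_\tau(a,\rho)$ is smooth in its three variables. Let $P$ be a projection of $X_o$ onto the range
of $L_{a_*}$. Let $\Theta$ be a vector of integrals against smooth functions which restricts to an isomorphism on $\ker L_{a_*}$. The derivative of $(P\F_\tau,\Theta)$ with respect to $\rho$ is
invertible at $\tau=0$, $a=a_*$, $\rho=0$. By the implicit function theorem, $\rho_\tau$ is a smooth function of $(\tau,a,\Theta\rho_\tau)$. A change of variables shows that $\Theta\rho_\tau$ is smooth in
$\tau$. Thus $\rho\in\mathcal C^2$.

Suppose now that $\rho\in\mathcal C^j$ for some $j\geq2$. By \eqref{smoothG}, $G\in\mathcal C^{j-1}$. Near the poles $\wt u\neq0$, and the equation $\F=0$ reads
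$$
z'+\rho r''+\rho'r'=(r-\rho z')\,\frac{|\Gamma'|\,G}{(k-1)m\,\wt u\circ\Gamma}.
$$
The functions $r$, $z'$ and $r''$ are smooth and odd, hence divisible by $\sin s$, and $r'\neq0$ near the poles. Since $\rho$ is smooth elsewhere, we get $\rho'=h\sin s$ with $h\in\mathcal C^{j-1}$. Then
$$
\rho''=h\cos s+\sin s\,\partial_sh\in\mathcal C^{j-1},
$$
which implies $\rho\in\mathcal C^{j+1}$. By induction $\rho$ is smooth. Being also even, it defines a $C^\infty$ hypersurface. q.e.d.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Approximation and proof of the theorems}

The profiles of sections 5 and 6 need not come from solutions in $\Omega$, so we replace them by polynomial ones. If $a\neq0$ is polynomial and $Y$ runs over a basis of $\mathcal H_m$, the voltages
$u_Y|_{\partial\Omega}$ given by lemma \ref{poly} are independent. Indeed, a constant trace forces $u_Y$, and hence $Y\wt U$, to be constant, so that $Y=0$. In view of lemmas \ref{same} and \ref{reg}, it
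only remains to solve $\F(a,\rho)=0$.

\medskip

Proof of theorem \ref{ball}: Take $a_*$, $\rho_*$ and $E$ from proposition \ref{kernel}. The map \eqref{joint} is a surjective Fredholm operator, and these form an open set. By \eqref{cont} and lemma \ref{poly},
we may move a basis of $E$ slightly and assume that $E$ consists of polynomial profiles.

Apply the implicit function theorem to the equation $L_{a+\beta}\rho=0$, with unknowns $(\rho,\beta)\in X_e\times E$ and parameter $\wt a\in C^4$. For every $a$ near $a_*$ it has a solution near $(\rho_*,0)$. We choose $a$
polynomial, and we rename $a+\beta$ and $\rho$ as $a_*$ and $\rho_*$. Now $a_*$ is polynomial and $L_{a_*}\rho_*=0$ with $0\neq\rho_*\in X_e$. Moreover $L_{a_*}$ is still Fredholm, $\wt a_*\neq0$ at the poles, and
\eqref{joint} is still onto.

As in \cite{CR}, we divide out the trivial solutions. Since $\F(a,0)=0$, the map
$$
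\mathcal G(t,\rho,\beta)=\frac1t\,\F(a_*+\beta,t\rho)=\int_0^1\partial_\rho\F(a_*+\beta,\theta t\rho)\,\rho\,d\theta
$$
is smooth near $(0,\rho_*,0)$. By lemma \ref{lin}, $\mathcal G(0,\rho,\beta)=(k-1)L_{a_*+\beta}\rho$. So $\mathcal G$ vanishes at $(0,\rho_*,0)$, and there its derivative in $(\rho,\beta)$ is $k-1$ times the map
\eqref{joint}. We obtain a smooth curve $(\rho(t),\beta(t))$ through $(\rho_*,0)$ with
$$
\F\big(a_*+\beta(t),\,t\rho(t)\big)=0 .
$$
For small $t\neq0$ the domain $D=D_{t\rho(t)}$ is different from $D_0$ and has the required properties. q.e.d.

\medskip

Proof of theorem \ref{family}: Take the spheroid of proposition \ref{onto} and place a similar copy of it inside $\Omega$. Let $\mathcal O\subset\V$ be the set of profiles such that $\wt a\neq0$ at the poles and
$L_a$ is onto with a kernel of dimension $2d$. It is nonempty, and it is open by \eqref{cont}. So it contains a polynomial profile $a$. By lemma \ref{lin} and the implicit function theorem, the small solutions of
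$\F(a,\rho)=0$ form a smooth submanifold of $X_e$ of dimension $2d$ which contains $0$. The corresponding domains $D_\rho$ are the desired family. q.e.d.

\medskip

Proof of theorem \ref{generic}: Let $D_0$, $\mathcal O$ and the polynomial profile $a$ be as in the last proof, with $D_0$ centered at the origin. Let $D=x_0+\ep D_0\Subset\Omega$, where $x_0$ is on the $z$ axis. For
$\varphi\in S_Y$, separation of variables shows that the solution of \eqref{cond} is $Y$ times a function of $(r,z)$. We use the regularity theory for transmission problems, which become coercive elliptic systems after flattening
the interface and reflecting (see \cite{Mo}, chapter 6). On each side of an analytic interface the solution is analytic up to the interface, and its $C^j$ norms there are controlled by its $H^1$ norm in a neighborhood. So the
rescaled trace on $\partial D$ defines an extendable profile $a(\varphi,D)$, which depends continuously on $\varphi$.

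If $a(\varphi,D)\in\mathcal O$, the last proof gives the family for $\varphi$. The set of those $\varphi$ for which this happens for some $D$ is open. We show that it is dense.

By lemma \ref{poly} and symmetry, $u_Y=YH+v$, where $v\in\dot H^1(\R^n)$ and $H$ is an invariant harmonic polynomial on $\R^{n+2m}$. Let $p$ be the degree of $H$, and $H_p$ its homogeneous part of degree $p$. The traces of the
functions $Yh$, with $h$ an invariant harmonic polynomial on $\R^{n+2m}$, are dense in $S_Y$. Fix one such $h$. For small $\theta>0$ let $x_0=(0,1-\theta)$ and
$$
h_0=h+\sum_{l=0}^pc_l\,\Phi_l\Big(\frac{x-x_0}{\theta}\Big),\qquad\Phi_l=\partial_z^l\big(r^2+(z-2)^2\big)^{1-m-n/2}.
$$
On the axis, near the origin, $\Phi_l$ is a nonzero multiple of $(2-z)^{2-2m-n-l}$, and the Taylor polynomials of degree $p$ of these $p+1$ functions are independent. An invariant harmonic polynomial is determined by its restriction to the axis.
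So we can choose the $c_l$, bounded as $\theta\to0$, in such a way that
$$
h_0(x)=H_p(x-x_0)+O(|x-x_0|^{p+1}).
$$
The functions $Y\Phi_l$ are bounded and have finite Dirichlet integral in $\{z<1\}$. By scaling, $Y(h_0-h)\to0$ in $H^1(\Omega)$ as $\theta\to0$. We fix a small $\theta$ and put
$$
h_\ep(x)=h_0(x)+\ep^pH\Big(\frac{x-x_0}{\ep}\Big)-H_p(x-x_0).
$$
As $\ep\to0$ we have $Yh_\ep\to Yh_0$ in $H^1(\Omega)$, while $H^\ep(x)=\ep^{-p}h_\ep(x_0+\ep x)$ tends to $H$ locally uniformly with all its derivatives.

Let $u_\ep$ be the solution for the inclusion $x_0+\ep D_0$ and the voltage $\varphi_\ep=Yh_\ep|_{\partial\Omega}$. The function $v_\ep(x)=\ep^{-m-p}(u_\ep-Yh_\ep)(x_0+\ep x)$ lies in $H^1_0((\Omega-x_0)/\ep)$ and satisfies
$$
\di\big((1+(k-1)\chi_{D_0})\nabla v_\ep\big)=-(k-1)\di\big(\chi_{D_0}\nabla(YH^\ep)\big).
$$
So $v_\ep$ is bounded in $\dot H^1(\R^n)$, and it converges weakly to the only solution of the limit equation in that space, which is $v$. By the estimates quoted above, $a(\varphi_\ep,x_0+\ep D_0)\to a$ in $\V$. Hence this profile
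belongs to $\mathcal O$ for small $\ep$. q.e.d.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Appendix}

In a thin body the potential is almost the same on both faces. So a current applied to the upper face can create local maxima on an insulated part of the lower one.

\begin{lemma}\label{thin}
For every $d\geq1$ there are a spheroid, a compact interval $I\subset(0,\pi)$ and a profile $a\neq0$ such that $\N a\geq0$ on $(0,\pi)$, $\N a=0$ on $I$, and $I$ contains $d$ disjoint compact intervals on each of which the maximum of
$a$ exceeds its values at both endpoints.
\end{lemma}

Proof: The statement is invariant under dilations, so we work with the spheroid $r^2+z^2/\delta^2<1$, $\delta$ small. Let $\D_0=\D-\partial_z^2$, with $\D$ as in \eqref{meridian}. Then $\D_0r^m=0$. For a function $f$ on $[0,1]$ we define
$$
Q[f]=rf'-(1-r^2)\D_0f .
$$
Let $\phi(t)$ be smooth, concave and nondecreasing, with $\phi(t)=t$ near $0$ and $\phi$ constant for $t\geq4^{-m}$. With $t=r^m$ we have
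$$
\D_0\phi(r^m)=m^2r^{2m-2}\phi''(t)-q\,(\phi(t)-t\phi'(t)),
$$
and therefore
$$
Q[\phi(r^m)]\geq mt\phi'(t)+(1-r^2)\,q\,(\phi(t)-t\phi'(t))>0\qquad\text{for }0<r<1 .
$$
Let $\psi$ be smooth, with $\psi=0$ on $[0,1/4]$, $\psi=r^m$ on $[3/4,1]$, and with $d$ strict local maxima in $(1/3,1/2)$. On $[3/4,1]$ we have $Q[\psi]=mr^m>0$. So we can fix a small $\eta>0$ such that $f=\phi(r^m)+\eta\psi$ satisfies
$Q:=Q[f]>0$ on $(0,1]$. Notice that $f$ has $d$ strict local maxima in $(1/3,1/2)$, and that $f=r^m$ and $Q=mr^m$ near $0$.

Take $\zeta\in C_c^\infty(1/4,3/4)$ with $0\leq\zeta\leq1$ and $\zeta=1$ on $[1/3,1/2]$, and put
$$
W=f-\frac{z^2}{2}\D_0f+\delta z\,\frac{\zeta Q}{\sqrt{1-r^2}} .
$$
Near the axis $W=r^m$. Since $|z|\leq\delta$, we have $W=f+O(\delta^2)$ and $\D W=O(\delta^2)$ in the half ellipse. On its two faces $z=\pm\delta\sqrt{1-r^2}$, the vector $\mathbf n=(\delta^2r,z)$ is an outer normal and
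$$
\mathbf n\cdot\nabla W=\delta^2(1\pm\zeta)Q+O(\delta^4).
$$
We define $a$ by
$$
\N a=\delta^2(1\pm\zeta)\,Q/|\mathbf n| .
$$
The right side is a non-negative, nonzero profile. It vanishes on the arc $I$ of the lower face where $1/3\leq r\leq1/2$. If $V$ is the corresponding solution of \eqref{meridian}, then
$$
\D(V-W)=O(\delta^2),\qquad\mathbf n\cdot\nabla(V-W)=O(\delta^4),
$$
and $V-W=0$ on the axis.

The function $\Xi=2n+1+r^2+z^2$ satisfies $\D\Xi=2n-q\Xi\leq-1$, because $q\geq1$, and $\mathbf n\cdot\nabla\Xi=2\delta^2$ on both faces. Hence, for a large $C$ independent of $\delta$, each of the two functions $\Psi=\pm(V-W)-C\delta^2\Xi$
has $\D\Psi>0$ inside, $\dn\Psi<0$ on the meridian and $\Psi<0$ on the axis. Such a function has no positive maximum. So $|V-W|\leq C\delta^2\Xi$, and
$$
a=f(r)+O(\delta^2)\qquad\text{on }I .
$$
For small $\delta$, fixed intervals around the $d$ maxima of $f$ have the stated property. q.e.d.

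%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
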